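\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation*}{Notation}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\m}{{\mathfrak m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
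\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\TS}{TS}

\begin{document}
\title{Tensor structures and Fourier-Mukai partners}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every symmetric monoidal structure on a connected, smooth and proper Calabi-Yau category is the tensor product of complexes on a proper orbifold. The same holds for rigid symmetric monoidal structures on the derived category of any twisted smooth projective variety. As an application, we count all tensor structures on the derived category of a twisted $K3$ surface.
\end{abstract}

\section{Introduction}

The derived category $D^b(X)$ of a smooth projective variety may have several geometric origins, the Fourier-Mukai (FM) partners of $X$. For a $K3$ surface they are well understood:
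\begin{itemize}
\item[(1)] The partners are characterized by Hodge theory (Mukai \cite{Mu}, Orlov \cite{Or}), and so are the twisted partners (Huybrechts-Stellari \cite{HS}).
\item[(2)] The number of partners is given by the formula of Hosono-Lian-Oguiso-Yau \cite{HLOY}, and the number of twisted partners by the formula of Ma \cite{Ma}.
\end{itemize}

Each untwisted partner $Y$ equips $D^b(X)$ with a tensor product, from which $Y$ can be recovered (Balmer \cite{Ba}; see \cite{BHL} for stacks). Thus FM partners are commutative multiplications on one fixed category. It is natural to ask for the converse: does every commutative multiplication have a geometric origin? If so, the FM number has a meaning inside the category, and a ``noncommutative variety'' is commutative exactly when it admits a commutative multiplication. In this paper we answer this question.

By a {\it tensor structure\/} we mean a $\C$-linear symmetric monoidal structure on the enhanced (dg or $\infty$-) category, exact in each variable. It is {\it rigid\/} if all objects are dualizable. A smooth and proper category $\cC$ is {\it connected\/} if $HH^0(\cC)=\C$, and {\it Calabi-Yau\/} if its Serre functor is isomorphic to a shift. An {\it orbifold\/} is a connected smooth separated Deligne-Mumford stack of finite type over $\C$ with trivial generic stabilizer.

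\begin{theorem}[Theorem \ref{reconstruction}]\label{main1}
Let $\cC$ be a connected, smooth and proper category over $\C$ with a tensor structure. Assume one of the following.

$({\rm a})$ $\cC$ is Calabi-Yau.

$({\rm b})$ The tensor structure is rigid, and the underlying category is $D^b(X,\alpha)$ for a smooth projective variety $X$ and a class $\alpha\in{\rm Br}(X)$.

\noindent
Then there is a proper orbifold $Y$, unique up to isomorphism, with a symmetric monoidal equivalence $(\cC,\otimes)\simeq(D^b(Y),\otimes^L_{\cO_Y})$.
\end{theorem}

Hence, up to equivalence, the rigid tensor structures on $D^b(X)$ correspond bijectively to the orbifold FM partners of $X$. When $K_X$ is trivial there are no other tensor structures. Orbifolds cannot be avoided, because of the McKay correspondence.

The earlier results known to us assume more about the tensor structure. The theorems of \cite{Ba} and \cite{BHL} start from a tensor category which is already geometric, and Ito \cite{It} glues the spectra of the geometric tensor structures. Toledo Castro \cite{TC} compares a tensor triangulated structure with the standard one when $\pm K_X$ is big, under hypotheses on its unit and its spectrum. Iwanari \cite{Iw} recognizes derived quotient stacks among the tensor categories generated by objects with a vanishing exterior power. In Theorem \ref{main1} nothing is assumed about the unit, the spectrum, generators or $t$-structures. It may be viewed as a derived counterpart of Deligne's theorem on abelian tensor categories of moderate growth \cite{De}, whose method is the first step of our proof. We use the enhancement in an essential way, and we prove nothing about tensor products given only on the triangulated category.

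For $K3$ surfaces Theorem \ref{main1} leads to a counting formula. Let $\TS(S,\alpha)$ be the set of tensor structures on $D^b(S,\alpha)$ modulo symmetric monoidal equivalence, and let $T$ be the kernel of $\alpha$ on the transcendental lattice. For an even hyperbolic lattice $M$, the hyperplanes orthogonal to the $(-2)$-vectors cut the set of positive vectors into {\it cells\/} of various dimensions.

\begin{theorem}[Theorem \ref{formula}]\label{main2}
For a twisted projective $K3$ surface $(S,\alpha)$ the set $\TS(S,\alpha)$ is finite, and
\[
\#\TS(S,\alpha)=\sum_M\ \sum_\sigma\ \#\Bigl(O_{Hodge}(T)\backslash O(D_M)/O(M,\sigma)\Bigr).
\]
Here $M$ runs over the isometry classes of even lattices of signature $(1,\rho(S)-1)$ with $(D_M,q)\simeq(D_T,-q)$, the cell $\sigma$ runs over representatives of the $O(M)$-orbits of cells, and $O(M,\sigma)$ is its stabilizer.
\end{theorem}

For $\alpha=0$, the terms with $\sigma$ open add up to the formula of \cite{HLOY}, which is the case $d=1$ of Ma's formula. We also find that the Kuznetsov component of a cubic fourfold is the derived category of a $K3$ surface if and only if it has a tensor structure (Corollary \ref{cubic}).

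The paper is arranged as follows. In Sect.2 we show that tensor structures on connected Calabi-Yau categories are rigid, and we prepare some $2$-periodic commutative algebra. In Sect.3 we construct $2$-periodic points of a tensor category and spread them out to \'etale charts. In Sect.4 we glue the charts to a proper orbifold, remove the periodicity, and prove Theorem \ref{main1}. Sect.5 contains Theorem \ref{main2} and its corollaries.

\begin{notation*}
We work with $\C$-linear stable $\infty$-categories \cite{Lu}; small ones are assumed idempotent complete. We write $\RHom$ for the mapping complex, $\pi_i=H^{-i}$, and $\Hom=\pi_0\RHom$. An {\it algebra\/} is an $E_\infty$-algebra, a {\it monoid\/} is a commutative monoid in the homotopy category, and a {\it ring\/} is an ordinary commutative $\C$-algebra. We put
\[
\Lambda:=\C[u^{\pm1}],\qquad u\in\pi_2\Lambda,
\]
and $R_\Lambda:=R\otimes\Lambda$ for a ring $R$. A $\Lambda$-module is {\it even\/} if its $\pi_1$ vanishes. A family of exact functors is {\it conservative\/} if it kills no nonzero object. Smooth affine varieties may be disconnected. The discriminant form of an even lattice $M$ is denoted by $(D_M,q)$.
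\end{notation*}

\section{Preliminaries}

\subsection{Smooth and proper tensor categories}

Let $\cC\neq0$ be a smooth and proper category with a tensor structure, with unit $\one$. Put $\cD:={\rm Ind}(\cC)$. For a $\C$-algebra $A$, let $\cD_A$ be the category of $A$-modules in $\cD$ and $\cC_A$ the subcategory of compact objects. The functor $\Gamma:=\RHom(\one,-):\cD_A\to\Mod(A)$ commutes with colimits and with base change in $A$. We use the following standard facts (see \cite{TV}).
\begin{itemize}
\item $\cC$ has a classical generator $G$ and a Serre functor, its exact endofunctors have adjoints, and $HH^*(\cC)$ is finite dimensional.
\item An object $M\in\cD_A$ is compact if and only if $\RHom(G,M)$ is a perfect $A$-module.
\item The functor $A\mapsto\cC_A$ commutes with filtered colimits.
\end{itemize}

\begin{prop}\label{rigid}
If $\cC$ is connected and Calabi-Yau, every tensor structure on $\cC$ is rigid.
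\end{prop}

\begin{proof}
Let $[a,-]$ be the right adjoint of $a\otimes-$, and put $Da:=[a,\one]$. If the Serre functor is $[d]$, then Serre duality, applied twice, gives
\[
\RHom(Da,b)\simeq\RHom(b,Da[d])^*\simeq\RHom(a\otimes b,\one[d])^*\simeq\RHom(\one,a\otimes b).
\]
Consider the composition
\[
\RHom(a,b)\stackrel{D}{\to}\RHom(Db,Da)\simeq\RHom(\one,b\otimes Da)\to\RHom(a,b),
\]
where the last map comes from the canonical map $b\otimes Da\to[a,b]$. It is an endomorphism of the diagonal bimodule, hence a scalar. For $a=b=\one$ all the maps are equivalences, so the scalar is not zero. Therefore ${\rm id}_a$ lies in the image of $\Hom(\one,a\otimes Da)\to\Hom(a,a)$. This is the criterion for $a$ to be dualizable (\cite{LMS}, III.1).
\end{proof}

From now on until the end of Sect.4, the tensor structure is assumed to be rigid. The Serre functor is then $-\otimes\omega$ for an invertible object $\omega$.

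\subsection{Periodic algebras}

For a regular ring $R$ of finite dimension, an $R_\Lambda$-module is perfect if and only if its $\pi_0$ and $\pi_1$ are finitely generated. We denote by $N/(s_1,\dots,s_n)$ the iterated cone of elements $s_i\in R$ on a module $N$.

\begin{lemma}\label{nakayama}
Let $R$ be a regular local ring, $s_1,\dots,s_n$ elements of its maximal ideal, and $N$ a perfect $R_\Lambda$-module. If $N/(s)$ is even, then $N$ is even, $s$ is a regular sequence on $\pi_0N$, and $\pi_0(N/(s))=(\pi_0N)/(s)$. In particular $N/(s)=0$ implies $N=0$.
\end{lemma}

\begin{proof}
By induction we may assume $n=1$. The long exact sequence shows that $s_1$ is surjective on $\pi_1N$ and injective on $\pi_0N$. Apply Nakayama's lemma.
\end{proof}

The next lemma is a countable form of the existence of residue fields for rational $E_\infty$-rings (\cite{Mat}, \cite{BSY}).

\begin{lemma}\label{null}
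A nonzero $\Lambda$-algebra $A$ with $\pi_*A$ of countable dimension over $\C$ admits a map of $\Lambda$-algebras $A\to\Lambda$.
\end{lemma}

\begin{proof}
For $a\in\pi_0A$ there is $c\in\C$ such that $a-c$ is not invertible, since otherwise $\pi_0A$ would contain the field $\C(a)$ of uncountable dimension. Then the algebra $A/(a-c)$ is nonzero. For $a\in\pi_1A$, the algebra $A':=A\otimes_{\Sym(\C[1])}\C$ in which $a$ is killed is nonzero, because $A$ is an extension of $A'$ by $A'[1]$. Both operations preserve countable dimension. Perform countably many of them, in such a way that each element of a basis of $\pi_0$ and of $\pi_1$ of each stage is eventually treated. The colimit is nonzero and has $\pi_0=\C$, $\pi_1=0$. So it is $\Lambda$.
\end{proof}

A {\it finite cell algebra\/} is obtained from $\Lambda$ by finitely many operations $A\mapsto A\otimes_{\Sym(\C[i])}\C$. By the existence of semi-free resolutions, every $\Lambda$-algebra is a filtered colimit of finite cell algebras.

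\begin{lemma}\label{cell}
For a finite cell algebra $A$ there is a map $A\to R_\Lambda$, with $\Spec R$ a smooth affine variety, such that $-\otimes_AR_\Lambda$ is conservative on $\Mod(A)$.
\end{lemma}

\begin{proof}
Conservativity is stable under base change and composition. By induction we may thus assume that $A$ arises from $R'_\Lambda$, with $R'$ smooth, by killing one element $a\in\pi_i$. If $i$ is odd, then $a=0$ and $A\simeq R'[y]_\Lambda$. If $i$ is even, we may assume $a\in R'$. Let $\Spec R$ be the disjoint union of finitely many smooth affine strata of $\{a=0\}$. The $A$-module $A\otimes_{R'}R$ is an extension of $R_\Lambda$ by $R_\Lambda[1]$. So $N\otimes_AR_\Lambda=0$ implies $N\otimes_{R'}R=0$. We also have $N[a^{-1}]=0$. Thus the complex of $R'$-modules $N$ has zero fiber at every prime, and $N=0$.
\end{proof}

\section{Points and charts}

In this section the tensor products are taken over $\Lambda$ unless otherwise indicated.

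\subsection{Points of a tensor category}

\begin{definition}
Let $A$ be a $\Lambda$-algebra. For a monoid $P$ in $\cC_A$ put
\[
x_P:\cD_\Lambda\to\Mod(A),\qquad x_P(M):=\Gamma(P\otimes M).
\]
We call $P$ an {\it $A$-point\/} if the unit $A\to x_P(\one)$ and the products $x_P(M)\otimes_Ax_P(N)\to x_P(M\otimes N)$ are equivalences. An $R_\Lambda$-point is called a {\it point over\/} $R$, or over $\Spec R$. A point over $\C$ is a {\it closed point}.
\end{definition}

It suffices to test the condition on products for $M=N=G\otimes_{\C}\Lambda$. Hence points can be pulled back along all maps of $\C$-algebras. Moreover, a point consists of a compact object and two morphisms subject to finitely many conditions. So {\it a point over a filtered colimit of algebras is defined at some finite stage}. This is the reason for working with monoids.

A colimit preserving $\Lambda$-linear symmetric monoidal functor $x:\cD_\Lambda\to\Mod(A)$ gives an $A$-point. Indeed, let $x_*$ be the right adjoint of its extension to $\cD_A$, and put $P:=x_*A$. This is an algebra. By the projection formula $x_P\simeq x$, so $P$ is compact. By the Barr-Beck theorem, $W\mapsto P\otimes_AW$ is an equivalence from $\Mod(A)$ to the category of $P$-modules. We call such points {\it strict}.

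For any $A$-point $P$, the multiplication gives an equivalence
\begin{equation}\label{projection}
P\otimes_Ax_P(M)\stackrel{\simeq}{\longrightarrow}P\otimes M,
\end{equation}
as one sees by applying $\Gamma(-\otimes N)$ for all $N\in\cC_\Lambda$. For an $A$-point $P$ and an $A'$-point $Q$ we put
\[
I(P,Q):=\Gamma(P\otimes Q).
\]
This is a monoid in perfect $A\otimes A'$-modules, compatible with base change.

\begin{lemma}\label{basic}
$(1)$ Two closed points $P,Q$ are isomorphic if and only if $I(P,Q)\neq0$.

$(2)$ For an $A$-point $P$, the functor $W\mapsto P\otimes_AW$ is right adjoint to $x_P$ on homotopy categories.
\end{lemma}

\begin{proof}
(1) The monoid $I(P,P)$ maps to $\Gamma(P)=\Lambda$, so it is nonzero. Conversely, if $I:=I(P,Q)\ne0$, then $\pi_*I$ is a nonzero finite graded commutative $\pi_*\Lambda$-algebra, and there is a map of monoids $I\to\Lambda$. We obtain a map of monoids $Q\to P\otimes Q\simeq P\otimes I\to P$. It induces a monoidal transformation $x_Q\to x_P$. On the rigid category $\cC_\Lambda$ such a transformation is invertible. Hence $Q\simeq P$.

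(2) The unit is $M\to P\otimes M$ followed by the inverse of (\ref{projection}). The counit is the map $\Gamma(P\otimes P)\otimes_AW\to\Gamma(P)\otimes_AW=W$ given by the multiplication. By associativity, both triangle identities reduce to the unit axiom of $P$.
\end{proof}

\subsection{Existence of points}

The next proposition adapts the construction of Deligne (\cite{De}, \S 1--2). In his abelian setting every nonzero algebra is faithfully flat. This fails here, and we add an argument for conservativity. A module over an algebra $B$ in $\cD_\Lambda$ is called {\it free\/} if it is a finite direct sum of copies of $B$ and $B[1]$.

\begin{prop}\label{deligne}
Let $E_1,\dots,E_k\in\cC_\Lambda$. There are finitely many algebras $B_i$ in $\cD_\Lambda$ such that all $B_i\otimes E_j$ are free, the $\pi_*\Gamma(B_i)$ have countable dimension, and the functors $B_i\otimes-$ are conservative on $\cD_\Lambda$.
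\end{prop}

\begin{proof}
We first show that every $E\in\cC_\Lambda$ is killed by a Schur functor $S_\lambda$. For some $N$, the object $E\otimes G$ is a summand of an iterated extension of $N$ shifts of $G$. By induction the rank of $\RHom(G,E^{\otimes m})$ over $\Lambda$ is $O(N^m)$. On the other hand $E^{\otimes m}=\bigoplus_\lambda V_\lambda\otimes S_\lambda E$, where $V_\lambda$ runs over the irreducible representations of $\mathfrak S_m$, and $\sum\dim V_\lambda\geq\sqrt{m!}$. So some $S_\lambda E$ vanishes. Note also that the categorical dimension $\dim E$ lies in a finite dimensional ring, so that $\dim E+j$ is invertible for $|j|\gg0$.

It now suffices to prove the following claim, and to apply it to the $E_j$ in turn.

\smallskip
{\it Let $B$ be an algebra and $F$ a dualizable $B$-module such that $S_\lambda F=0$ and $\dim F+j$ is invertible for all $|j|\geq j_0$, for some $j_0\ge 1$. Then $F$ becomes free over each member of a finite conservative family of $B$-algebras.}
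\smallskip

We use induction on $|\lambda|$, and take tensor products over $B$. If $\lambda$ is empty, then $B=0$. Otherwise put
\[
B_+:=\Sym(F\oplus F^\vee)[\delta^{-1}],
\]
where $\delta$ is the coevaluation $B\to F\otimes F^\vee$. Define $B_-$ in the same way from $F[1]$. Let $B_0$ be the localization of $B$ killing $F$, which is the colimit of the tensor powers of ${\rm cone}(F\otimes F^\vee\to B)$. Over $B_+$ the tautological maps $B_+\to B_+\otimes F\to B_+$ compose to $\delta$. Hence $B_+\otimes F\simeq B_+\oplus F'$. If $\mu$ arises from $\lambda$ by removing a box, then $S_\mu F'$ is a summand of $S_\lambda(B_+\oplus F')=0$. So the induction hypothesis applies over $B_+$, and similarly over $B_-$. Over $B_0$ the module $F$ is zero.

It remains to show that $B_+,B_-,B_0$ are conservative. Assume $B_+\otimes M=0$, and let $f:C\to M$ be a map from a compact $B$-module. Then $\delta^jf=0$ in $\Hom(C,\Sym(F\oplus F^\vee)\otimes M)$ for some $j\geq j_0$. Up to a nonzero constant $\delta^j$ is the coevaluation of $\Sym^jF$. Thus $\Sym^jF\otimes f=0$. The partial trace of the symmetrizer of $F^{\otimes i+1}$ over the last factor is $(\dim F+i)/(i+1)$ times the symmetrizer of $F^{\otimes i}$. Therefore $\Sym^iF$ is a retract of $\Sym^{i+1}F\otimes F^\vee$ for $i\geq j_0$, and we get $\Sym^{j_0}F\otimes f=0$. Every map from a compact module to $\Sym^{j_0}F\otimes M$ factors through some $\Sym^{j_0}F\otimes f$. Hence $\Sym^{j_0}F\otimes M=0$.

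Likewise $B_-\otimes M=0$ implies $\bigwedge^{j_0}F\otimes M=0$. If both hold, then $S_\nu F\otimes M=0$ whenever $|\nu|\geq j_0^2$, so a tensor power of $F$ kills $M$. As $F$ is a retract of $F\otimes F\otimes F^\vee$, we get $F\otimes M=0$, that is, $M\simeq B_0\otimes M$. This proves the claim.

All the algebras constructed are countable colimits of compact objects, which gives the assertion on the dimension.
\end{proof}

\begin{corollary}\label{enough}
$(1)$ Every closed point is isomorphic to a strict one.

$(2)$ There is a point $Q$ over a smooth affine variety such that $x_Q$ is conservative on $\cD_\Lambda$.
\end{corollary}

\begin{proof}
If $B\otimes G$ is free, then $B$ is a compact generator of the category of $B$-modules, and $\Gamma$ identifies this tensor category with $\Mod(\Gamma B)$. So $M\mapsto\Gamma(B\otimes M)$ is a strict $\Gamma B$-point.

(1) Apply Proposition \ref{deligne} to $G$ and to the given closed point $P$. For some $i$ the free module $B_i\otimes P$ is nonzero. By Lemma \ref{null} we obtain a strict closed point $P'$ with $I(P',P)\neq0$. Now use Lemma \ref{basic}.

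(2) Apply Proposition \ref{deligne} to $G$, and put $A:=\prod_i\Gamma B_i$. We obtain an $A$-point whose functor is conservative. It is the pull-back of an $A'$-point $Q'$ for a finite cell algebra $A'$, and then $x_{Q'}$ is conservative too. Pull $Q'$ back along the map of Lemma \ref{cell}.
\end{proof}

\subsection{Formal neighborhoods}

\begin{prop}\label{formal}
Let $P$ be a closed point. There is a point $\widehat P$ over a power series ring $\C[[t]]=\C[[t_1,\dots,t_n]]$ whose closed fiber is $P$, and such that $I(P,\widehat P)$ is a finite product of copies of the residue algebra $\Lambda$ of $\C[[t]]_\Lambda$.
\end{prop}

\begin{proof}
We may assume that $P$ is strict. Put $x:=x_P$ and $H:=x(P)=I(P,P)$. Since $\Gamma(P\otimes P\otimes P)\simeq H\otimes H$, the insertion of a unit in the middle makes $\pi_*H$ a finite commutative Hopf algebra over $\pi_*\Lambda$; the antipode is the exchange of the two factors. By Kostant's theorem (\cite{Ko}, \S 3), its dual is the smash product of a group algebra and the enveloping algebra of a Lie superalgebra. By finiteness the group is finite, say of order $g$, and the Lie superalgebra is purely odd. Choosing idempotents and odd generators, we get an equivalence of algebras
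\begin{equation}\label{hopf}
H\simeq\Lambda^{g}\otimes\Sym(V[1]),\qquad V=\Lambda^n.
\end{equation}

We use the Hodge filtration of derived de Rham cohomology, defined by a universal property (compare \cite{Ra}). Consider filtered objects $F^0\leftarrow F^1\leftarrow\cdots$ of $\cD_\Lambda$. The functor $\gr^0$ from filtered algebras to algebras preserves limits and filtered colimits, so it has a left adjoint $\Inf$. We have $\Inf(\Sym M)=\Sym M'$, where
\[
M':=(0\leftarrow M[-1]\leftarrow0\leftarrow\cdots),\qquad\gr^0M'=M,\quad\gr^1M'=M[-1].
\]
Every algebra $B$ is a sifted colimit of algebras $\Sym M$. It follows that $\gr^0\Inf(B)=B$, that $\gr\Inf(B)=\Sym_B(\gr^1\Inf(B))$, and that $\Inf$ commutes with $x$. For a $B$-module $N$ placed in weight one, the right adjoint of $\gr$ sends $B\oplus N$ to a filtered algebra whose $\gr^0$ is the split square-zero extension $B\oplus N[1]$. Hence $\gr^1\Inf(B)=L_B[-1]$, where $L_B$ is the cotangent complex.

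The $P$-module $L_P[-1]$ has the form $P\otimes W$. Applying $x$, we find $H\otimes W\simeq L_H[-1]\simeq H\otimes V$, so $W\simeq V$. Therefore $\gr\Inf(P)=P\otimes\Lambda[t_1,\dots,t_n]$. For $E\in\cC_\Lambda$ put
\[
\widehat x(E):=\lim_m\ \Gamma\bigl(E\otimes F^0\Inf(P)/F^m\Inf(P)\bigr).
\]
This functor is lax symmetric monoidal, and $\widehat x(E)$ has a complete filtration with $\gr\widehat x(E)=x(E)\otimes\Lambda[t]$. For $E=\one$ all graded pieces are even, so the $t_i$ lift and $\widehat x(\one)\simeq\C[[t]]_\Lambda$. In general $\widehat x(E)$ is derived $(t)$-complete, and $\widehat x(E)/(t)\simeq x(E)$, as one checks on graded pieces. By the derived Nakayama lemma its homotopy groups are finitely generated, so it is perfect. The map $\widehat x(E)\otimes_{\widehat x(\one)}\widehat x(E')\to\widehat x(E\otimes E')$ is an equivalence modulo $(t)$, hence an equivalence. Thus $\widehat x$ defines a strict point $\widehat P$ over $\C[[t]]$ with closed fiber $P$.

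Finally, $I(P,\widehat P)=\widehat x(P)$ is the completion of $x(\Inf P)=\Inf(H)$. We use (\ref{hopf}). The factor $\Lambda^g$ has zero cotangent complex and contributes itself. For $M=V[1]$ and $j>0$, the filtered module $\Sym^jM'$ has $F^0=F^{j+1}=0$, and its graded pieces lie in the weights from $j-n$ to $j$. So its quotient $F^0/F^m$ vanishes unless $m\leq j<m+n$, and the terms with $j>0$ form a pro-zero system. Hence $I(P,\widehat P)\simeq\Lambda^g$. The $t_i$ map to zero in each factor, which identifies that factor with $\C[[t]]_\Lambda/(t)$.
\end{proof}

\subsection{\'Etale charts}

\begin{definition}
Let $P$ be a point over a smooth affine variety $U$, with fibers $P_r$ for $r\in U(\C)$. We say that $P$ is {\it \'etale at\/} $r$ if the localization of $I(P_r,P)$ at $r$ is even and its $\pi_0$ is a reduced finite dimensional ring. A {\it chart\/} is a point which is \'etale at every $r$.
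\end{definition}

\begin{lemma}\label{etale}
Let $P,Q$ be points over smooth affine varieties $U,V$ respectively.

$(1)$ If $P$ is \'etale at $r$, it is a chart over an affine neighborhood of $r$.

$(2)$ If $P$ is a chart, then $I(Q,P)$ is even, and $\Spec\pi_0I(Q,P)$ is finite over $V\times U$ and \'etale over $V$. A closed point $(v,r)$ lies in its image if and only if $Q_v\simeq P_r$.
\end{lemma}

\begin{proof}
The modules $\pi_iI(Q,P)$ are coherent on $V\times U$. By Lemmas \ref{nakayama} and \ref{basic}, both vanish at $(v,r)$ if and only if $Q_v\not\simeq P_r$. Assume that $Q_v\simeq P_r$ and that $P$ is \'etale at $r$. For a regular system of parameters $s$ of $V$ at $v$ we have $I(Q,P)/(s)\simeq I(P_r,P)$ near $(v,r)$. By Lemma \ref{nakayama} and the local criterion of flatness, $I(Q,P)$ is even at $(v,r)$, and its $\pi_0$ is flat over $V$ with reduced finite fiber. So over a neighborhood of $(v,r)$ it is even and \'etale over $V$. This proves (2). Taking $Q=P$ and $v=r$, and restricting to the points $(r',r')$ of this neighborhood, we get (1).
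\end{proof}

\begin{prop}\label{chart}
There is a chart $P$ such that $x_P$ is conservative on $\cD_\Lambda$.
\end{prop}

\begin{proof}
We first show that every closed point $P_0$ is a fiber of a chart. The point $\widehat P$ of Proposition \ref{formal} is defined over a finitely generated $\C[t]$-subalgebra of $\C[[t]]$. By Artin approximation \cite{Ar}, there are an \'etale neighborhood $(U,r)$ of $0\in\mathbb A^n$ and a point $P$ over $U$ which agrees with $\widehat P$ modulo $\m^2$, where $\m=(t)$.

Let $J$ be either $I(P_0,\widehat P)$ or the completion of $I(P_0,P)$ at $r$. The complete filtration $J\otimes_{\C[[t]]}\m^j$ gives a spectral sequence with
\[
E_1=\pi_*I(P_0,P_0)\otimes_{\C}\C[t].
\]
The differential $d_1$ is $\C[t]$-linear and depends only on the base change of $J$ to $\C[t]/\m^2$. Hence the $E_2$-page is the same in the two cases. In the first case $(E_1,d_1)$ is a sum of Koszul complexes. So $E_2$ is concentrated in filtration $0$, where it is a subring of $\pi_*I(P_0,P_0)$ isomorphic to $\pi_*\Lambda^g$. Thus in the second case the spectral sequence also degenerates, and $\pi_*J$ maps isomorphically onto this subring. So $P$ is \'etale at $r$, and Lemma \ref{etale} (1) applies.

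Now let $Q$ be the point of Corollary \ref{enough} (2), over $V$. As $P$ runs over all charts, the images of the \'etale maps $\Spec\pi_0I(Q,P)\to V$ cover $V$. Finitely many suffice; let $P$ be their disjoint union. Then $x_Q(P)$ is even and faithfully flat over $V$. If $x_P(M)=0$, then $P\otimes M=0$ by (\ref{projection}). Applying $x_Q$, we get $x_Q(M)=0$, and $M=0$.
\end{proof}

\section{Reconstruction of the orbifold}

\subsection{The stack of points}

We fix a chart $P$ over $U=\Spec R$ as in Proposition \ref{chart}. Every closed point is isomorphic to some $P_r$, since $x_P$ does not kill it. Put
\[
R_1:=\pi_0I(P,P),\qquad Z:=\Spec R_1.
\]
By Lemma \ref{etale}, $Z$ is finite over $U\times U$ and \'etale over each factor. Since $x_P$ is monoidal and $R_1$ is flat, we have
\begin{equation}\label{kunneth}
\pi_*\Gamma(P\otimes_\Lambda P\otimes_\Lambda M)\simeq R_1\otimes_R\pi_*x_P(M).
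\end{equation}
As usual, the unit, the multiplication and the symmetry of $P$ then make $(R,R_1)$ a Hopf algebroid and $\pi_*x_P(M)$ a comodule. The quotient of the groupoid $Z\rightrightarrows U$ is a smooth separated Deligne-Mumford stack $Y$ of finite type, with an \'etale atlas $p:U\to Y$. The comodules $\pi_ix_P(M)$ are quasi-coherent sheaves $\cH_i(M)$ on $Y$, for $i\in\Z/2$. They are coherent when $M$ is compact. The stack $Y$ does not depend on $P$, because two choices can be compared through their disjoint union.

A point $Q$ over a smooth affine variety $V$ defines a morphism $V\to Y$ with $U\times_YV=\Spec\pi_0I(P,Q)$. Indeed, this scheme is \'etale and surjective over $V$. Computing $\pi_0\Gamma(P\otimes_\Lambda P\otimes_\Lambda Q)$ once with $x_P$ and once with $x_Q$ shows that it is a torsor under the groupoid.

Let $P'$ be the point over $U\times\Gm$ obtained from $P$ by the base change
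\[
R_\Lambda\to R[\lambda^{\pm1}]_\Lambda,\qquad u\mapsto\lambda u.
\]
It defines a morphism
\[
a:U\times\Gm\to Y,\qquad a(r,1)=p(r).
\]
We have $P\otimes_\C P=P\otimes_\Lambda P'$. So $\pi_*\Gamma(P\otimes_\C P)$ is flat over $R[u^{\pm1}]$, and the analogue of (\ref{kunneth}) holds for tensor products over $\C$. Thus for both $k=\Lambda$ and $k=\C$ we have a flat graded Hopf algebroid $(\pi_*\Gamma P,\ \pi_*\Gamma(P\otimes_kP))$. Let $\cA_k$ be its category of graded comodules. The functor
\[
h:\cD_k\to\cA_k,\qquad h(M):=\pi_*\Gamma(P\otimes_kM)
\]
is homological, conservative and lax symmetric monoidal, and it commutes with direct sums. For $k=\Lambda$ it is the pair $(\cH_0,\cH_1)$.

The next lemma is the standard construction of Adams resolutions (see \cite{PP} for a general account).

\begin{lemma}\label{adams}
$(1)$ For every injective $J\in\cA_k$ there is $\widetilde J\in\cD_k$ with $h(\widetilde J)=J$ such that $h:\Hom(M,\widetilde J)\to\Hom(hM,J)$ is bijective for all $M$.

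$(2)$ Assume that $\cA_k$ has finite injective dimension. Then every $N\in\cD_k$ is a finite iterated extension of shifts of the objects $\widetilde{J^s}$, where $J^\bullet$ is any finite injective resolution of $hN$. There is a functorial spectral sequence $\Ext^{s,*}(hM,hN)\Rightarrow\Hom^*(M,N)$ with finite filtration.
\end{lemma}

\begin{proof}
(1) Let $W$ be an $R_\Lambda$-module with $\pi_*W$ injective. Then $h(P\otimes_{R_\Lambda}W)$ is the cofree comodule on $\pi_*W$, and the assertion holds for it by Lemma \ref{basic} (2). Every injective comodule is a summand of one of these. The corresponding idempotent lifts by the bijection just proved, and it splits.

(2) Lift the embedding $hN\subset J^0$ to a map $N\to\widetilde{J^0}$, pass to the cone, and repeat. The process ends with an object killed by $h$, which is zero. Applying $\Hom^*(M,-)$ to the resulting tower gives the spectral sequence.
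\end{proof}

The category $\QCoh(Y)$ has finite injective dimension. Indeed, $\Ext^s(F,-)=0$ for coherent $F$ and $s>2\dim Y$ by the local-to-global spectral sequence, and Baer's criterion applies. So Lemma \ref{adams} (2) holds for $k=\Lambda$.

\begin{prop}\label{proper}
The stack $Y$ is proper. If $\cC$ is connected, $Y$ is an orbifold.
\end{prop}

\begin{proof}
Assume that $Y$ is not proper. Then we can find a smooth affine curve $C$, a function $s$ on $C$ with a single zero $c$, and a morphism $C\setminus c\to U$ whose composition to the coarse space of $Y$ does not extend over $c$. Let $Q$ be the pull-back of $P$ to $C\setminus c$. By the Thomason-Neeman localization theorem, $Q\oplus Q[1]$ extends to a compact object $W$ over $\cO(C)_\Lambda$.

The modules $\pi_ix_P(W)$ are coherent on $U\times C$. Away from $U\times c$ they are supported on the preimage of the graph of $C\setminus c\to Y$, which is closed in $U\times C$. Hence the action of $s$ on $\cH_i(W)$ is the direct sum of an automorphism and a nilpotent endomorphism. This property passes to cohomology groups, and it is stable under kernels, cokernels and extensions. By Lemma \ref{adams} (2) with $M=\one$, it holds for $N:=\pi_0\Gamma(W)$. So $s^jN=s^{j+1}N$ for some $j$. But $N$ is a finitely generated $\cO(C)$-module because $\cC$ is proper, and $N[s^{-1}]=\cO(C\setminus c)$. This contradicts Nakayama's lemma.

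If $Y$ is disconnected or has a nontrivial generic stabilizer, then $\QCoh(Y)$ is a product of two nonzero categories. In the second case one takes the sheaves on which the generic inertia acts trivially, and their complement. By Lemma \ref{adams}, $\cD_\Lambda$ decomposes accordingly. This gives a nontrivial idempotent in $HH^0(\cC_\Lambda/\Lambda)=\bigoplus_iHH^{2i}(\cC)$. If $HH^0(\cC)=\C$, this finite dimensional graded ring is local, a contradiction.
\end{proof}

\subsection{Removing the periodicity}

\begin{prop}\label{constant}
Under the hypotheses of Theorem $\ref{main1}$, we have $a(r,\lambda)\simeq p(r)$ for all $r\in U(\C)$ and $\lambda\in\C^\times$.
\end{prop}

\begin{proof}
Put $n:=\dim Y$. For $E\in\cC$ write $\cH(E)$ for the sum of the two sheaves $\cH_i(E\otimes_\C\Lambda)$. By Lemma \ref{nakayama}, $L:=\cH(\omega)$ is a line bundle, and $\cH(E\otimes\omega)\simeq\cH(E)\otimes L$.

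{\it Step 1. There is a nonzero map $L\to K_Y$.} Let $P_0$ be a closed point. Its unit $\eta:\one\to P_0$ is nonzero. By Serre duality in $\cC_\Lambda$ there is $\zeta:P_0\to\omega$ with $\zeta\eta\neq0$. The sheaves $\cH_i(P_0)$ have finite length, so $\Ext^s(\cH_i(P_0),L)=0$ for $s<n$. Thus $\zeta$, and hence $\zeta\eta$, has filtration at least $n$ in the spectral sequence of Lemma \ref{adams}. Therefore $H^n(Y,L)\neq0$, and we conclude by Serre duality on $Y$.

{\it Step 2. If $f:\PP^1\to Y$ has its image in the closure of $a(r\times\Gm)$, then $\deg f^*L=0$.} There is an object $E\in\cC$ such that $E\otimes\omega$ is a shift of $E$ and
\[
\Gamma(P_r\otimes_\C E)=\RHom(P_r^\vee,E\otimes_\C\Lambda)\neq0.
\]
In the case (a) we take $E=G$. In the case (b), $P_r^\vee$ is a nonzero periodic perfect twisted complex on $X$, and we take for $E$ the skyscraper sheaf at a point of its support. Since $E$ is defined over $\C$, this nonvanishing is preserved by the base change $u\mapsto\lambda u$. So the support of $\cH(E)$ contains $a(r\times\Gm)$. The quotient $F$ of $f^*\cH(E)$ by its torsion is then a nonzero vector bundle with $F\otimes f^*L\simeq F$. Hence $\deg f^*L=0$.

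{\it Step 3.} Assume that the proposition fails. Then, for $r$ general in some component of $U$, the map $a(r,-)$ is not constant on the coarse space. Since $Y$ is proper, over the geometric generic point of this component it extends to $\PP^1$ after a substitution $\lambda\mapsto\lambda^N$ (see \cite{BV}). Spreading out, we obtain a dominant morphism $V\times\PP^1\to Y$ with $V$ smooth. For a general member $f:\PP^1\to Y$ of this family, the differential
\[
\cO^{\oplus\dim V}\oplus\cO(2)\to f^*T_Y
\]
is generically surjective and nonzero on $\cO(2)$. So $\deg f^*K_Y<0$. By Step 1 we have $\deg f^*L\leq\deg f^*K_Y<0$ for general $f$. This contradicts Step 2.
\end{proof}

\begin{corollary}\label{graded}
Under the same hypotheses, $\cA_\C$ is equivalent, as a symmetric monoidal category, to the category of $\Z$-graded quasi-coherent sheaves on $Y$.
\end{corollary}

\begin{proof}
The scheme $Z':=\Spec\pi_0\Gamma(P\otimes_\C P)$ is the fiber product of $p$ and $a$. Let $U^\circ\subset U$ be the dense open subset over which $Y$ has trivial stabilizers. By Proposition \ref{constant}, $Z'$ and $Z\times\Gm$ coincide over $U^\circ\times\Gm$. Both are \'etale over $U\times\Gm$, hence normal with this part dense, and both are finite over $U\times U\times\Gm$. So $Z'\simeq Z\times\Gm$. The groupoid laws agree over $U^\circ$, where $Z\to U\times U$ is a monomorphism, and hence everywhere. Thus our graded Hopf algebroid is the tensor product of $(R,R_1)$, placed in degree $0$, with $(\pi_*\Lambda,\pi_*\Lambda\otimes_\C\pi_*\Lambda)$. The assertion follows by faithfully flat descent along $\C\to\pi_*\Lambda$.
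\end{proof}

\begin{theorem}\label{reconstruction}
Under the hypotheses of Theorem $\ref{main1}$ there is a symmetric monoidal equivalence $\cC\simeq D^b(Y)$. Every proper orbifold with this property is isomorphic to $Y$.
\end{theorem}

\begin{proof}
By Proposition \ref{rigid} the tensor structure is rigid in both cases, so the preceding results apply. By Corollary \ref{graded}, the functor $h$ amounts to a conservative family of cohomological functors $h^i:\cD\to\QCoh(Y)$, $i\in\Z$. The object $h(\one)$ is $\cO_Y$ in degree $0$, and
\begin{equation}\label{flat}
h(M)\otimes h(N)\stackrel{\simeq}{\to}h(M\otimes N)\quad\text{if $h(N)$ is flat}.
\end{equation}

For injective sheaves $J,J'$ placed in degree $0$, Lemma \ref{adams} gives $\RHom(\widetilde J,\widetilde{J'})=\Hom(J,J')$. So $J\mapsto\widetilde J$ extends to a fully faithful exact functor on bounded complexes of injectives,
\[
\Psi:D^b(\QCoh Y)\to\cD,\qquad h^i\circ\Psi=H^i.
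\]
By Lemma \ref{adams} (2) its image consists of the objects with finitely many nonzero $h^i$. For $E\in\cC$ the sheaf $\bigoplus_ih^i(E)$ is coherent, because $\Gamma(P\otimes_\C E)$ is perfect. Conversely, for $F\in D^b(Y)$ the complex $\RHom(G,\Psi F)$ is perfect because $Y$ is proper, and so $\Psi F\in\cC$. Thus $\Psi$ identifies $D^b(Y)$ with $\cC$.

It remains to compare the tensor structures. By (\ref{flat}), the images under $\Psi$ of the flat sheaves form a full symmetric monoidal subcategory of $\cD$. Its mapping spaces are discrete, so $h^0$ identifies it with the ordinary symmetric monoidal category of flat sheaves. In particular $B:=\Psi(p_*\cO_U)$ is an algebra in $\cD$. Let $U_\bullet$ be the \v Cech nerve of $p$, whose terms are affine, and put $B^m:=B^{\otimes m+1}$. For $M\in\cC$, and more generally for $M$ in the image of $\Psi$, we have
\begin{equation}\label{cech}
H^i\Gamma(B^m\otimes M)=\Gamma(U_m,h^iM)
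\end{equation}
naturally in $m$. The formula extends to all $M\in\cD$ by filtered colimits. Hence $M\mapsto\Gamma(B^\bullet\otimes M)$ defines a $\C$-linear, colimit preserving, lax symmetric monoidal functor
\[
\Phi:\cD\to\lim_m\Mod(\cO(U_m))=D_{qc}(Y),\qquad H^i\circ\Phi=h^i.
\]
It preserves the unit. By (\ref{flat}) and (\ref{cech}), the map $\Phi(M)\otimes\Phi(N)\to\Phi(M\otimes N)$ is an equivalence for $N=B$. Every injective sheaf is a summand of the direct image of an $R$-module, and $R$-modules have finite projective resolutions. So $B$ generates $\cD$ as a localizing subcategory, and $\Phi$ is symmetric monoidal. Finally $\Phi\circ\Psi$ is the identity on injective sheaves, hence an equivalence of $D^b(\QCoh Y)$ preserving cohomology sheaves. Therefore $\Phi$ restricts to a symmetric monoidal equivalence $\cC\simeq D^b(Y)$.

If $\cC=D^b(Y')$ as a tensor category, then the pull-back to an affine \'etale atlas $U'\to Y'$ is a conservative chart, with groupoid $U'\times_{Y'}U'$. Since $Y$ does not depend on the chart, $Y\simeq Y'$.
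\end{proof}

\begin{remark}
The hypotheses of Theorem \ref{main1} cannot simply be omitted. The vertexwise tensor product of representations of the Kronecker quiver is a non-rigid tensor structure on $D^b(\PP^1)$ (cf.\ \cite{LS}). Complexes of super vector spaces form a rigid Calabi-Yau example which is not connected. Lastly, glue a projective line from $\C[z]$ and $\C[z^{-1}]$ with $z$ of degree $2$. Its perfect complexes form a rigid tensor category, whose underlying category is that of a graded Kronecker quiver and is connected, smooth and proper. It is not the tensor category of an orbifold, since the Serre functor shifts the skyscraper sheaves at $0$ and $\infty$ by different amounts. In this example Proposition \ref{constant} fails.
\end{remark}

\section{The counting formula}

We first describe the orbifolds which occur in dimension two. A {\it configuration\/} on a $K3$ surface is a possibly empty finite set of smooth rational curves with negative definite intersection matrix.

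\begin{prop}\label{CY2}
Let $\cC$ be a connected, smooth and proper category with Serre functor $[2]$ and $HH_1(\cC)=0$. The tensor structures on $\cC$, up to equivalence, correspond bijectively to the isomorphism classes of pairs $(S',\Sigma)$, where $S'$ is a projective $K3$ surface with $D^b(S')\simeq\cC$ and $\Sigma$ is a configuration on $S'$.
\end{prop}

\begin{proof}
By Theorem \ref{reconstruction} we must classify the proper orbifolds $Y$ with $D^b(Y)\simeq\cC$. Applying the Serre functor to $\cO_Y$, we see that $\dim Y=2$ and that $K_Y$ is trivial. So the stabilizers lie in $SL_2(\C)$, the coarse space has rational double points, and $Y$ is the canonical smooth stack over it. The minimal resolution $S'$ of the coarse space is a smooth proper algebraic surface, hence projective, and $K_{S'}$ is trivial. The McKay correspondence gives $D^b(Y)\simeq D^b(S')$ (see \cite{CT}). Since $HH_1=0$, the surface $S'$ is a $K3$ surface. We take for $\Sigma$ the set of exceptional curves. Conversely, every configuration can be contracted to rational double points of a projective surface, and the canonical stack of this surface is derived equivalent to $S'$.
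\end{proof}

\begin{corollary}\label{cubic}
The Kuznetsov component of a smooth cubic fourfold admits a tensor structure if and only if it is equivalent to the derived category of a $K3$ surface.
\end{corollary}

\begin{proof}
It satisfies the hypotheses of Proposition \ref{CY2} by \cite{Ku}.
\end{proof}

Let $M$ be an even lattice of signature $(1,\rho-1)$. Two vectors $v,v'\in M\otimes\R$ of positive square lie in the same {\it cell\/} if $(v,v')>0$ and if, for every $\delta\in M$ with $(\delta,\delta)=-2$, the numbers $(v,\delta)$ and $(v',\delta)$ have the same sign in $\{+,0,-\}$. Let $\mathcal F(M)$ be the set of cells.

For a twisted projective $K3$ surface $(S,\alpha)$ put $T:=T(S,\alpha)$. Let $\mathcal G$ be the finite, possibly empty, set of isometry classes of even lattices $M$ of signature $(1,\rho(S)-1)$ with $(D_M,q)\simeq(D_T,-q)$. A choice of such an isometry gives a homomorphism $O_{Hodge}(T)\to O(D_M)$.

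\begin{theorem}\label{formula}
The set $\TS(S,\alpha)$ is finite, and
\[
\#\TS(S,\alpha)=\sum_{M\in\mathcal G}\ \sum_{\sigma\in O(M)\backslash\mathcal F(M)}\#\Bigl(O_{Hodge}(T)\backslash O(D_M)/O(M,\sigma)\Bigr).
\]
\end{theorem}

\begin{proof}
We count the pairs $(S',\Sigma)$ of Proposition \ref{CY2}, using the standard facts on $K3$ surfaces from \cite{Hu}. By \cite{Ma}, Sect.2.2, we have $D^b(S')\simeq D^b(S,\alpha)$ if and only if there is a Hodge isometry $T(S')\simeq T$. The configurations on $S'$ correspond bijectively to the cells of $NS(S')$ contained in the nef cone: to a cell one assigns the curves orthogonal to it.

Consider the triples $(M,\sigma,\varphi)$, where $M\in\mathcal G$, $\sigma\in\mathcal F(M)$, and $\varphi:(D_M,q)\to(D_T,-q)$ is an isometry. The right hand side of the formula counts these triples modulo $O(M)\times O_{Hodge}(T)$. A pair $(S',\Sigma)$ defines such a class, with $M=NS(S')$ and with $\varphi$ the gluing map of $H^2(S',\Z)$.

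Every class arises in this way. Indeed, $\varphi$ glues $M$ and $T$ to the $K3$ lattice with a period, which belongs to a projective $K3$ surface $S'$. The isometry $(-1,-1)$ and the Weyl group of $M$ preserve $\varphi$, and they move $\sigma$ into the nef cone.

If two pairs define the same class, there is a Hodge isometry between their second cohomology lattices which matches the cells. The reflections fixing a cell act transitively on the Weyl chambers adjacent to it. So we may assume that the isometry also matches the ample cones. By the Torelli theorem the pairs are isomorphic.

Finally, ${\rm Aut}(S')$ has a rational polyhedral fundamental domain on the effective nef cone by Sterk's theorem. Hence there are only finitely many orbits of cells.
\end{proof}

\begin{corollary}
$(1)$ $D^b(S,\alpha)$ admits a tensor structure if and only if $(S,\alpha)$ has an untwisted FM partner.

$(2)$ If $NS(S)=\Z H$ with $(H,H)=2n$, then $D^b(S)$ has exactly $2^{\tau(n)-1}$ tensor structures up to equivalence, namely those of its FM partners. Here $\tau(n)$ is the number of primes dividing $n$, and $\tau(1)=1$.

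$(3)$ If $NS(S)$ is the hyperbolic plane, then $D^b(S)$ has exactly two tensor structures up to equivalence, although $S$ is its only FM partner.
\end{corollary}

\begin{proof}
Assertion (1) follows from Proposition \ref{CY2}. In (2) and (3) we have $\mathcal G=\{NS(S)\}$. In (2) there are two cells, exchanged by $-1$, and $O_{Hodge}(T)=\{\pm1\}$. The group $O(D_M)/\{\pm1\}$ has order $2^{\tau(n)-1}$. In (3) the discriminant group is trivial, and there are two orbits of cells. They correspond to $S$ and to the orbifold obtained by contracting the section of its elliptic fibration.
\end{proof}

\end{document}
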